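# Groups that grow more slowly than Grigorchuk's group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first Grigorchuk group has growth $\exp(r^{0.7674\ldots+o(1)})$, and no group of superpolynomial growth with a smaller exponent was known. We construct infinite finitely generated torsion groups of growth at most $\exp(r^{3/4+o(1)})$. We also show that $\exp(r^\beta)$ is the growth function of a group for every $\beta\in(3/4,1)$. In the other direction, every finitely generated permutational wreath product over an infinite transitive set has growth at least $\exp(r^{2/3})$.

## 1. Introduction

Let $v_G(r)$ be the size of the ball of radius $r$ in a finitely generated group $G$. Write $u\preceq v$ if $u(r)\le v(Cr)$ for some $C$ and all large $r$. Write $u\sim v$ if $u\preceq v\preceq u$.

### Previous results

Grigorchuk [12] constructed the first groups of intermediate growth. Let $\eta_+\approx2.4675$ be the positive root of $X^3-X^2-2X-4$, and put
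$$\alpha_0=\log2/\log\eta_+\approx0.7674 .$$
The first Grigorchuk group $\mathcal G$ satisfies $v_{\mathcal G}\preceq\exp(r^{\alpha_0})$, by Bartholdi [2] and Muchnik–Pak [17]. Erschler and Zheng [11] proved that $\log\log v_{\mathcal G}(r)/\log r\to\alpha_0$.

For a right action of $G$ on a set $X$ with base point $o$, the *inverted orbit* of a word $s_1\cdots s_\ell$ is $\{os_{i+1}\cdots s_\ell:0\le i\le\ell\}$. Let $\Delta(r)$ be its maximal size over words of length at most $r$. Bartholdi and Erschler [3] showed that $\Delta\succeq r^{1/2}$ on every infinite orbit. For a boundary orbit $X$ of $\mathcal G$ they showed that $\Delta\sim r^{\alpha_0}$, and that the wreath product $(\mathbb Z/2)\wr_X\mathcal G$ has growth $\sim\exp(r^{\alpha_0})$.

In [4] they realized $\exp f$ as a growth function whenever $f(2r)\le2f(r)\le f(\eta_+r)$ for large $r$. They also raised the problem of whether any group has growth strictly between polynomial and $\exp(r^{\alpha_0})$. Grigorchuk's Gap Conjecture [13] excludes only the range below $\exp(\sqrt r)$. As of November 2026, the growth of $\mathcal G$ was still the smallest known intermediate growth [14].

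### New results

**Theorem A.**

1. *For every $\beta>3/4$ there is an infinite torsion group $G$, generated by a finite bounded automaton, with $v_G\preceq\exp(r^\beta)$.*
2. *This group has an infinite orbit $X$ on the boundary of its tree such that $\Delta\preceq r^\beta$ and $(\mathbb Z/2)\wr_XG$ has growth $\preceq\exp(r^\beta)$.*
3. *There is an infinite $2$-generated torsion group with $v(r)\le\exp(r^{3/4+o(1)})$.*

An infinite finitely generated torsion group is not virtually nilpotent. By Gromov's theorem [15], all these groups therefore have superpolynomial growth. This solves the problem of [4].

**Theorem B.** *Let $2<\Lambda<2^{4/3}\approx2.5198$. Let $f:[1,\infty)\to(0,\infty)$ be nondecreasing, with $f(r)=o(r)$ and*
$$f(2r)\le2f(r)\le f(\Lambda r)\quad\text{for all large }r .$$
*Then some finitely generated, residually finite torsion group has growth $\sim\exp f$. In particular, $\exp(r^\beta)$ is the growth function of such a group for every $\beta\in(3/4,1)$.*

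**Theorem C.** *Let a finitely generated group $G$ act transitively on an infinite set $X$.*

1. *For every nontrivial finitely generated group $L$, the group $L\wr_XG$ has growth $\succeq\exp(r^{2/3})$.*
2. *If $\Delta\preceq r^\beta$, then $\beta\ge2/3$.*

So the infimum of the growth exponents of these wreath products, and that of inverted orbits, both lie in $[2/3,3/4]$. The bounds in [3] give $[1/2,\alpha_0]$. We do not determine these infima, and we do not settle the Gap Conjecture.

### The idea

The Schreier graphs of groups of Grigorchuk type are paths. The growth of such a group is controlled by the rate at which a word can carry points from one end of the path to the other.

For a *fixed* word, a *random* path of this type with $N$ vertices is crossed at rate about $1/N$. However, each path has its own bad words. We therefore join about $N^2$ independent random paths in series. A point that crosses the long path must cross every piece, and a union bound shows that no word is bad for all the pieces.

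The result is a path with $d\approx N^3$ vertices that *every* word crosses at rate at most about $d^{-1/3}$. Used as the first level of a self-similar group, it gives the exponent $1/(1+\frac13)=\frac34$.

Our paths are Schreier graphs of fragmented dihedral groups in the sense of Nekrashevych [18]. Traverses, and their behaviour under inclusions and coverings, come from Bartholdi, Nekrashevych and Zheng [6]. The random pieces are Schreier graphs of the groups in [12, 7]. Theorem B uses a diagonal product, in the spirit of [16, 8]. Theorem C is a short combination of known random walk estimates, credited in Section 5.

Actions are on the right. The letters $C,c$ denote positive constants that may change from line to line.

## 2. Wires of small conductance

Fix $m\ge2$ and put
$$A=\mathbb Z/2,\qquad B=(\mathbb Z/2)^m,\qquad F=A*B,\qquad\theta=\frac{2^{m-1}}{2^m-1}>\frac12 .$$
Words are written in the alphabet $S=A\sqcup B$. Every letter has a *type*, $A$ or $B$, and there is one identity letter of each type. We write $|w|$ for the length of a word and $|g|$ for the word length of $g\in F$. The reversed word $\bar w$ represents the inverse of $w$.

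A *label* of type $A$ or $B$ is a nonzero homomorphism from that group to $\mathbb F_2$, extended by zero to letters of the other type. A *wire* $W$ is a path with vertices $1,\dots,d$, where $d\ge2$, whose edges carry labels of alternating types. A letter $s$ exchanges the endpoints of each edge whose label takes the value $1$ on $s$, and fixes all other vertices. This defines a transitive action of $F$.

Let $w=s_1\cdots s_L$. A *trajectory* of $w$ is a sequence $(x_t)_{0\le t\le L}$ of vertices with $x_t=x_{t-1}s_t$. Exactly one trajectory passes through a given vertex at a given time.

A *traverse* is a segment $(x_t)_{p\le t\le q}$ of a trajectory such that $\{x_p,x_q\}=\{1,d\}$ and $x_t\notin\{1,d\}$ for $p<t<q$. Its *duration* is $q-p$. Let $T_W(w)$ be the number of traverses of $w$. The *conductance* of $W$ is
$$\kappa(W)=\sup_{|w|\ge1}\frac{T_W(w)}{|w|}.$$
At most two traverses start at any given time, so $\kappa(W)\le2$.

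**Lemma 2.1.** *If $W'$ is a subpath of $W$ with at least one edge, then $T_W(w)\le T_{W'}(w)$.*

*Proof.* Each traverse of $W$ contains a segment that joins the two ends of $W'$ and stays in the interior of $W'$ in between. This segment is a traverse for the action on $W'$. It determines the trajectory in $W$, and it lies in only one traverse of that trajectory. ∎

Suppose both end edges of $W$ have type $A$, and let $\omega$ be a label of type $B$. The *fold* $W^\omega$ consists of two copies of $W$, with the two copies of the vertex $d$ joined by an edge labelled $\omega$. Its ends are the two copies of the vertex $1$, and its end edges again have type $A$.

**Lemma 2.2.** *If $\omega$ is a uniformly random label of type $B$, then $\mathbb E\,T_{W^\omega}(w)\le\theta\,T_W(w)$ for every word $w$.*

*Proof.* An *excursion* is a segment of a trajectory in $W$ that starts and ends at $1$, avoids $1$ in between, and visits $d$. Each excursion contains two traverses, and each traverse lies in at most one excursion. Hence there are at most $T_W(w)/2$ excursions.

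For an excursion $e$, let $b(e)\in B$ be the product of the $B$-letters that it reads while at $d$. Since $B$ fixes $d$, the projection $W^\omega\to W$ is equivariant. A lifted trajectory changes copy exactly when it lies over $d$ and reads a letter on which $\omega$ equals $1$.

The traverses of $W^\omega$ are therefore exactly the two lifts of each excursion $e$ with $\omega(b(e))=1$. This event has probability $\theta$ if $b(e)$ is nontrivial, and probability $0$ otherwise. ∎

Call a wire *standard* if its first edge has type $B$ and its last edge has type $A$.

**Theorem 2.3.** *For every $n\ge1$ there is a standard wire $W$ with $(m+2)8^n+1$ vertices and $\kappa(W)\le73\,n\,\theta^n$.*

*Proof.* Put $N=2^n$ and $k=(m+2)N^2$. Note that $\theta^n\ge1/N$.

*Step 1: random pieces.* Start with a single edge of type $A$ and fold it $n-1$ times, using independent uniform labels. This gives a random wire $R$ with $N$ vertices. By Lemma 2.2, every word $u$ satisfies
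$$\mathbb E\,T_R(u)\le2\theta^{n-1}|u|\le4\theta^n|u| .$$

*Step 2: one sample that works for all words.* Let $R_1,\dots,R_k$ be independent copies of $R$. For a nonempty word $u$ put
$$Y_j=\min\{T_{R_j}(u)/(4N),\,1\}.$$
Since $e^y\le1+2y$ on $[0,1]$, we have $\mathbb Ee^{Y_j}\le\exp(2\theta^n|u|/N)$. Markov's inequality gives
$$\mathbb P\Big(\sum_jY_j\ge3k\theta^n|u|/N\Big)\le e^{-k\theta^n|u|/N}\le e^{-(m+2)|u|}.$$
As $|S|=2^m+2\le e^{m+2}/3$, the sum of these probabilities over all nonempty words is at most $\sum_{L\ge1}3^{-L}<1$. We can therefore fix $R_1,\dots,R_k$ so that
$$\sum_{j=1}^k\min\{T_{R_j}(u),\,4N\}\le12\,k\,\theta^n|u|\qquad\text{for every word }u.\tag{2.1}$$

*Step 3: removing the truncation.* Let $w$ have length $L$. We sort its traverses of the wires $R_j$ by duration.

A trajectory contains at most $L/N^2$ traverses of duration greater than $N^2$. There are $kN$ trajectories in all, so the number of these long traverses is at most $kL/N\le k\theta^nL$.

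Now fix $\ell\in\{1,2,4,\dots,N^2\}$ and consider traverses of duration in $(\ell/2,\ell]$. For $i\ge0$, let $u_i$ be the subword of $w$ read during the time interval $[i\ell,(i+2)\ell]\cap[0,L]$. Such a traverse that starts in $[i\ell,(i+1)\ell)$ is a traverse of $u_i$, and each trajectory contains at most two of them. Their number in $R_j$ is thus at most $\min\{T_{R_j}(u_i),4N\}$.

Since $\sum_i|u_i|\le2L$, inequality (2.1) bounds the total over $i$ and $j$ by $24k\theta^nL$. There are $2n+1$ values of $\ell$, so
$$\sum_{j=1}^kT_{R_j}(w)\le(48n+25)\,k\theta^nL\le73\,n\,k\,\theta^nL.\tag{2.2}$$

*Step 4: series connection.* Start with one vertex and attach $R_1,\dots,R_k$ in succession, each by an edge of type $B$. The result is a standard wire $W$ with $kN+1$ vertices. By Lemma 2.1 and (2.2),
$$T_W(w)\le\min_jT_{R_j}(w)\le73\,n\,\theta^n|w| .\qquad∎$$

**Corollary 2.4.** *For every $\gamma\in(0,1/3)$ there are $m$ and a standard wire $W$ with $d$ vertices such that $\kappa(W)\le d^{-\gamma}$.*

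*Proof.* Since $\theta\to1/2$ as $m\to\infty$, we can choose $m$ with $\theta<8^{-\gamma}$. Then take $n$ large. ∎

## 3. Proof of Theorem A

### Recursions

Let $E,E'$ be groups with fixed finite symmetric generating sets. A *recursion* from $E$ to $E'$ of degree $d$ is a homomorphism $E\to E'\wr_X\operatorname{Sym}(X)$ with $|X|=d$. Equivalently, it is an action of $E$ on $X$ together with *sections* $g_x\in E'$ satisfying $(gh)_x=g_xh_{xg}$. Recursions compose by the rules
$$(x,y)g=(xg,\ y\,g_x),\qquad g_{(x,y)}=(g_x)_y .$$

A recursion is *onto* if the action is transitive and, for some $x$, the map $g\mapsto g_x$ sends the stabilizer of $x$ onto $E'$. A composite of onto recursions is onto.

A recursion is *$(\eta,\tau)$-contracting* if $\sum_x|g_x|\le\eta|g|+\tau d$ for all $g$.

Let $\psi_1,\psi_2,\dots$ be recursions from $E$ to itself. Assume that $\psi_i$ has degree $d_i\ge2$ and is $(\eta_i,\tau_i)$-contracting with $\eta_i\le1$. Let $\Psi_j$ be the composite of $\psi_1,\dots,\psi_j$, and let $D_j=d_1\cdots d_j$ be its degree. Write $\Sigma_j(g)$ for the sum of the lengths of the sections of $\Psi_j(g)$. The next lemma is a version of the usual contraction argument [12, 2, 17].

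**Lemma 3.1.**

- (a) $\Sigma_j(g)\le\eta_1\cdots\eta_j|g|+2D_j\max_{i\le j}\tau_i$.
- (b) *On $\{g:\Sigma_j(g)\le s\}$, the map $\Psi_j$ takes at most $\exp\big(C(s+D_j\max_{i\le j}\log d_i)\big)$ values. Here $C$ depends only on the number of generators.*
- (c) *Suppose $d_i=d$, $\tau_i=1$ and $\eta_i\le d^{-\gamma}$ for $i\le l$, where $l$ is least with $d^l\ge r^{1/(1+\gamma)}$. Then $\Psi_l$ takes at most $\exp(Cr^{1/(1+\gamma)})$ values on the ball of radius $r\ge 2$. Here $C$ depends only on $d$ and the number of generators.*
- (d) *Suppose $E$ is a free group or a free product of two finite groups, with its usual generators. If $\eta_1\cdots\eta_j|g|<1$, then $\Psi_j(g)$ has finite order.*

*Proof.* (a) We have $\Sigma_j\le\eta_j\Sigma_{j-1}+\tau_jD_j$ and $\sum_{i\le j}D_i\le2D_j$.

(b) Written consecutively with separators, the sections form a string of length at most $s+D_j$. The permutation is an automorphism of a rooted tree of depth $j$. The number of these is
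$$\prod_{i\le j}(d_i!)^{D_{i-1}}\le\exp\big(2D_j\max_{i\le j}\log d_i\big).$$

(c) Apply (a) and (b), using $d^{-\gamma l}r\le r^{1/(1+\gamma)}$ and $d^l\le d\,r^{1/(1+\gamma)}$.

(d) In $E$, the stable length $\|h\|=\inf_t|h^t|/t$ is invariant under conjugation, and it is at least $1$ if $h$ has infinite order. Let $x$ lie in a cycle of $g$ of length $p$, and put $h=(g^p)_x$. At each point of this cycle, the section of $g^{pt}$ is conjugate to $h^t$. By (a),
$$pt\|h\|\le\Sigma_j(g^{pt})\le\eta_1\cdots\eta_j\,pt|g|+O(1)\qquad(t\to\infty).$$
Hence $\|h\|<1$, and $h$ has finite order. This holds for every $x$, so some positive power of $g$ lies in $\ker\Psi_j$. ∎

### The recursion of a wire

Let $W$ be a standard wire with vertices $1,\dots,d$. Then $A$ fixes $1$ and $B$ fixes $d$. Say that a trajectory *collects* the $A$-letters that it reads at $1$ and the $B$-letters that it reads at $d$. Each letter of a word $w$ is collected by exactly one trajectory. Let $w_x$ be the word collected by the trajectory that starts at $x$.

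This rule defines homomorphisms from $A$ and from $B$ to $F\wr\operatorname{Sym}(d)$. It therefore defines a recursion $\psi_W$ from $F$ to itself. If $w$ represents $g$, then $w_x$ represents $g_x$.

The recursion $\psi_W$ is onto. Indeed, let $u$ be a word of length $d-1$ that moves $1$ straight to $d$. Nothing is collected on this trip or on the return trip along $\bar u$. Given $w$, replace every $B$-letter $b$ by $ub\bar u$. The resulting word $\tilde w$ satisfies
$$1\cdot\tilde w=1,\qquad\tilde w_1=w,\qquad|\tilde w|\le2d|w|.\tag{3.1}$$

A *run* of a word is a maximal block of letters of one type. Let $\rho(w)$ be the number of runs. Let $\operatorname{alt}(w)$ be the number of pairs of adjacent letters of different types. Put
$$\operatorname{alt}_W(w)=\sum_x\operatorname{alt}(w_x),\qquad\lambda(W)=\sup_{|w|\ge1}\frac{\operatorname{alt}_W(w)}{|w|}.$$
Between collecting letters of different types, a trajectory makes a traverse. Hence $\lambda(W)\le\kappa(W)$.

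A whole run of $w$ is collected by a single trajectory. So replacing each run by its product, regarded as one letter of the same type, changes none of the numbers $\rho(w_x)$. It follows that
$$\sum_x\rho(w_x)\le\lambda(W)\,\rho(w)+d.\tag{3.2}$$
In particular, $\psi_W$ is $(\lambda(W),1)$-contracting, and hence $(\kappa(W),1)$-contracting.

We will also use larger alphabets. Let $A^+\to A$ and $B^+\to B$ be surjections from finite groups. Let letters of $A^+\sqcup B^+$ act on $W$ through these surjections, and let them be collected unchanged. This gives a recursion from $A^+*B^+$ to itself, and (3.2) still holds.

### Proof of A(1)

We may assume $\beta<1$. Put $\gamma=1/\beta-1<1/3$ and take $W$ from Corollary 2.4. Let $\psi_i=\psi_W$ for all $i$.

The recursions $\Psi_j$ define an action of $F$ on the rooted $d$-ary tree. Let $G$ be the image of $F$ in the automorphism group of the tree. It is generated by the automaton with states $A\cup B$. This automaton is bounded, because each state has at most one nontrivial section on each level.

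The group $G$ is transitive on every level, so it is infinite. For each $j$, the map $F\to G$ factors through $\Psi_j$. Lemma 3.1(c) gives $v_G(r)\le\exp(Cr^\beta)$, and Lemma 3.1(d) shows that $G$ is torsion. ∎

For example, $m=5$ gives groups generated by six involutions for every $\beta>\log8/\log(31/2)\approx0.7587$.

### Proof of A(2)

Let $o=ddd\ldots$ in the boundary $\partial$ of the tree. Its orbit $X$ projects onto every level, so it is infinite.

Let $F^+=A*(B\times\langle z\rangle)$, where $z$ has order $2$ and acts trivially on $W$. Let $F^+$ act on $\partial\times\mathbb F_2$ as follows: $A$ and $B$ act on the first coordinate, and $z$ exchanges only the two points over $o$. This is an action because $B$ fixes $o$. Its image is $(\mathbb Z/2)\wr_XG$.

For $g\in F^+$ and a vertex $x$ of $W$,
$$(x\xi,\epsilon)g=((xg)\xi',\epsilon'),\qquad\text{where }(\xi',\epsilon')=(\xi,\epsilon)g_x .$$
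Indeed, this holds for the generators and is preserved under products. So the action factors through every iterate of the recursion on $F^+$. By Lemma 3.1(c), the wreath product has growth $v(r)\le\exp(Cr^\beta)$.

Inserting copies of $z$ into a word lights any chosen subset of its inverted orbit. Hence $2^{\Delta(r)}\le v(2r+1)$, and $\Delta\preceq r^\beta$. ∎

### Proof of A(3)

Let $E$ be free of rank $2$. Fix $\gamma\in(0,1/3)$ and $m$ with $\theta<8^{-\gamma}$.

Some finite-index subgroup of $E$ surjects onto $F$. Conversely, the kernel of $F\to A\times B$ is free of rank $2^m-1$, so it surjects onto $E$.

A surjection $\pi$ from a finite-index subgroup, together with coset representatives $t_x$, defines an onto recursion by $g_x=\pi(t_xgt_{xg}^{-1})$. It satisfies $\sum_x|g_x|\le C|g|$.

Compose the recursion from $E$ to $F$, then $\psi_W$ with $W$ from Theorem 2.3, then the recursion from $F$ to $E$. The composite has degree at most $C8^n$ and contraction coefficient at most $Cn\theta^n$, with $C$ independent of $n$. For large $n$, it is therefore an onto recursion from $E$ to itself, of some degree $d$, that is $(d^{-\gamma},\tau)$-contracting for some $\tau$.

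Do this for a sequence of values $\gamma$ increasing to $1/3$. List the resulting recursions as $\psi_1,\psi_2,\dots$, repeating each one finitely often, but often enough that $d_i+\tau_i=O(i)$. Then $\eta_1\cdots\eta_j\le D_j^{-1/3+o(1)}$.

Let $G=E/\bigcup_j\ker\Psi_j$. This group acts transitively on a set of size $D_j$ for every $j$, so it is infinite. It is torsion by Lemma 3.1(d).

Given $r$, let $j$ be least with $D_j\ge r^{3/4}$. Then $j=O(\log r)$ and $D_j=r^{3/4+o(1)}$. Lemma 3.1(a) and (b) give $\log v_G(r)\le r^{3/4+o(1)}$. ∎

## 4. Proof of Theorem B

Put $\beta=\log2/\log\Lambda\in(3/4,1)$. The hypotheses give
$$c\,(r'/r)^\beta\le f(r')/f(r)\le C\,r'/r\qquad(1\le r\le r').\tag{4.1}$$
Choose $\gamma$ with $1/\beta-1<\gamma<1/3$. Choose a standard wire $W$ with $d$ vertices and $\kappa:=\kappa(W)\le d^{-\gamma}$. Put
$$\beta'=\frac1{1+\gamma}<\beta,\qquad\sigma=\frac{\gamma}{1/\beta-1}>1,$$
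and fix an integer $K$ with $K(\sigma-1)>3$. From now on, constants may depend on these choices and on $f$.

We will build finite groups $\Gamma_j$, each supplying the required growth on one range of radii, and take their diagonal product.

### Iterated wires

The $j$-th iterate of $\psi_W$ is the recursion of a standard wire $W_j$ with $d^j$ vertices. To see this, take one copy of $W_j$ for each vertex of $W$. For each $A$-edge of $W$, join the first vertices of the two corresponding copies. For each $B$-edge, join their last vertices. Keep the labels.

The composition rule shows that the resulting standard wire is $W_{j+1}$, and that $w_{(y,x)}=(w_y)_x$ as words. Put $\lambda_j=\lambda(W_j)$.

**Lemma 4.1.** *We have $\lambda_j/(2d)\le\lambda_{j+1}\le\kappa\lambda_j$ and $0<\lambda_j\le\kappa^j$.*

*Proof.* For any standard wire $U$ with $q$ vertices,
$$\operatorname{alt}_U(u)+\operatorname{alt}_U(u')\le\operatorname{alt}_U(uu')\le\operatorname{alt}_U(u)+\operatorname{alt}_U(u')+q.\tag{4.2}$$
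Applying (3.2) to $W_j$ and then to $W$, we get
$$t\operatorname{alt}_{W_{j+1}}(w)\le\operatorname{alt}_{W_{j+1}}(w^t)\le\kappa(\lambda_jt|w|+d^j)+d^{j+1}.$$
Letting $t\to\infty$ gives $\lambda_{j+1}\le\kappa\lambda_j$.

By (3.1), $\operatorname{alt}_{W_{j+1}}(\tilde w)\ge\operatorname{alt}_{W_j}(w)$, which gives the lower bound. Finally, (3.1) shows that $\lambda_1>0$, and we know that $\lambda_1\le\kappa$. ∎

The next lemma shows that long words can share their alternations evenly among the trajectories.

**Lemma 4.2.** *Let $q=d^j$ and let $M\ge q^3$ be an integer. There is a word $z$ of length at most $28qM/\lambda_j$ such that $\operatorname{alt}(z_x)\ge M$ for every vertex $x$ of $W_j$.*

*Proof.* Put $\ell=\lceil2q/\lambda_j\rceil\le3q/\lambda_j$. Let $u$ maximize $\operatorname{alt}_{W_j}$ among words of length $\ell$. For any word $w$, cut $w^\ell$ into $|w|$ pieces of length $\ell$. By (4.2),
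$$\ell\operatorname{alt}_{W_j}(w)\le|w|\,(\operatorname{alt}_{W_j}(u)+q).$$
Hence $\operatorname{alt}_{W_j}(u)\ge\lambda_j\ell-q\ge q$. The word $u\bar u$ fixes every vertex, and the numbers $a_x=\operatorname{alt}((u\bar u)_x)$ have sum at least $q$.

Let $h$ be a random word of length $q^3$ with independent letters. Each letter is chosen by picking a type uniformly and then a uniform letter of that type. A point then crosses each incident edge with probability $1/4$ per step. This symmetric walk on the path has eigenvalues $\cos^2(\pi i/(2q))$ for $0\le i<q$, and all but the first are at most $e^{-2/q^2}$. Thus
$$\mathbb P(xh=y)\ge1/q-e^{-2q}\ge1/(2q),$$
and so $\mathbb E\,a_{xh}\ge1/2$ for all $x$.

By Carathéodory's theorem in $\mathbb R^q$, there are words $h_0,\dots,h_q$ of length $q^3$ and weights $t_i\ge0$ with sum $1$ such that $\sum_it_ia_{xh_i}\ge1/2$ for all $x$. Put
$$z=\prod_{i=0}^qh_i\,(u\bar u)^{\lceil2Mt_i\rceil}\,\bar h_i .$$
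Each factor fixes every vertex, so $\operatorname{alt}(z_x)\ge\sum_i2Mt_ia_{xh_i}\ge M$. Moreover,
$$|z|\le2(q+1)q^3+2\ell(2M+q+1)\le4qM+8\ell M\le28qM/\lambda_j .\qquad∎$$

### Recursions with matching upper and lower bounds

Let $\hat F=A^{K+1}*B^{K+1}$, with coordinate projections $\pi_1,\dots,\pi_{K+1}:\hat F\to F$. Let $\chi_i$ be the recursion of $W$ on $\hat F$ in which letters act through $\pi_i$.

Let $\Phi_j$ be the composite of $j$ copies of $\chi_1$, followed by $j$ copies of $\chi_2$, and so on up to $\chi_K$. Its degree is $P_j=d^{Kj}$. Put $\mu_j=\lambda_j^K$.

Each of the $K$ blocks is a recursion of the wire $W_j$. By (3.2) and Lemma 3.1(a), the sections of $\Phi_j(g)$ satisfy
$$\sum_x|g_x|\le\mu_j|g|+2P_j.\tag{4.3}$$

**Lemma 4.3.** *Let $M\ge d^{3j}$ be an integer, and let $(h_x)$ be any family of $P_j$ elements of $F$ of length at most $M$. There is $g\in\hat F$ with $|g|\le28^KP_jM/\mu_j$ whose sections under $\Phi_j$ satisfy $\pi_{K+1}(g_x)=h_x$ for all $x$.*

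*Proof.* Let $\hat F_i$ be the quotient of $\hat F$ that keeps only the coordinates $i,\dots,K+1$ of each letter. The $i$-th block induces a recursion from $\hat F_i$ to $\hat F_{i+1}$. The composite of these recursions has sections $\pi_{K+1}(g_x)$.

Suppose we prescribe, at each vertex of $W_j$, an element of $\hat F_{i+1}$ of length at most an integer $M'\ge d^{3j}$. Take the word $z$ given by Lemma 4.2 for $M'$, and use it as the $i$-th coordinate of a word in $\hat F_i$.

The later coordinates do not affect the trajectories, and each letter is collected by exactly one trajectory. Each $z_x$ has at least $M'+1$ runs. We can therefore choose the later coordinates so that every trajectory spells its prescribed element. To do so, put the successive letters of that element in successive runs of the appropriate types, and put identity letters elsewhere.

The prescribed elements are thus the sections of an element of $\hat F_i$ of length at most $\lfloor28d^jM'/\lambda_j\rfloor$. This bound is again at least $d^{3j}$. Apply the construction for $i=K,K-1,\dots,1$. ∎

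### The scales

Let $r_j$ be the least positive integer with $f(r_j)\le\mu_jr_j$. It exists because $f(r)=o(r)$. The sequence $(r_j)$ is nondecreasing and tends to infinity. Choose $j_0$ with $r_{j_0}\ge2$. By minimality,
$$f(r_j)\le\mu_jr_j\le2f(r_j)\qquad(j\ge j_0).$$
For $j_0\le i\le j$, this and Lemma 4.1 give $r_j/r_i\ge\mu_i/(2\mu_j)\ge\frac12\kappa^{-(j-i)}$. Hence, by (4.1),
$$\sum_{i=j_0}^jf(r_i)\le Cf(r_j).\tag{4.4}$$

Also by (4.1), $r_j\le Cf(r_j)^{1/\beta}$. So $P_j^{-\gamma}\ge\mu_j\ge f(r_j)/r_j\ge cf(r_j)^{1-1/\beta}$, which gives
$$f(r_j)\ge cP_j^\sigma.\tag{4.5}$$

Finally, let $j>j_0$ and let $r$ be an integer with $r_{j-1}\le r<r_j$. By (4.1), $f(r)/r\le Cf(r_{j-1})/r_{j-1}\le C\mu_{j-1}$. Together with Lemma 4.1, the minimality of $r_j$, and (4.5) for $j-1$, this yields
$$\mu_jr\le f(r)\le C\mu_jr,\qquad f(r)\ge cP_j^\sigma.\tag{4.6}$$

### The group

For $j\ge j_0$ put $M_j=\lceil\mu_jr_j/P_j\rceil$. Choose a finite quotient $Q_j$ of $F$ into which the ball of radius $M_j$ injects, with $\log|Q_j|\le CM_j$.

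Such a quotient exists because $F$ is a right-angled Coxeter group, and hence has a faithful representation by integer matrices. On the ball of radius $M_j$ the entries are bounded by $C^{M_j}$. It suffices to reduce modulo the least integer exceeding $2C^{M_j}$.

Let $\Gamma_j$ be the finite quotient of $\hat F$ obtained by applying $\Phi_j$ and then mapping every section to $Q_j$ through $\pi_{K+1}$. Its permutations are automorphisms of a $d$-ary tree with $P_j$ leaves. Using (4.5), we get
$$\log|\Gamma_j|\le CP_jM_j\le Cf(r_j).\tag{4.7}$$

Let $\Gamma$ be the image of $\hat F$ in $\prod_{j\ge j_0}\Gamma_j$. It is finitely generated and residually finite.

For all $i\ge l$, the map $\hat F\to\Gamma_i$ factors through the $l$-th iterate of $\chi_1$. Given $g$, Lemma 3.1(d) shows that its image under this iterate has finite order for large $l$. Only finitely many finite factors remain, so $\Gamma$ is torsion.

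Now let $r$ be large, and define $j$ by $r_{j-1}\le r<r_j$.

**Lower bound.** Put $M=\lceil\mu_jr/P_j\rceil\le M_j$. By (4.6) and the choice of $K$, we have $M\ge cP_j^{\sigma-1}\ge d^{3j}$. The ball of radius $M$ in $F$ has at least $3^{M/2}$ elements, and it injects into $Q_j$. Lemma 4.3 gives
$$v_\Gamma(2\cdot28^Kr)\ge3^{P_jM/2}\ge\exp(cf(r)).$$

**Upper bound.** Let $l$ be least with $d^l\ge r^{\beta'}$. We count the images of the ball of radius $r$ in the factors $\Gamma_i$, in three ranges.

- The factors with $i<j$ together have at most $\exp(Cf(r))$ elements, by (4.7) and (4.4).
- The images in all factors with $i\ge l$ are determined by the $l$-th iterate of $\chi_1$. By Lemma 3.1(c), there are at most $\exp(Cr^{\beta'})$ joint possibilities.
- Let $j\le i<l$. If $Ki\ge l$, apply Lemma 3.1(c) to the first $l$ of the $Ki$ recursions that form $\Phi_i$. If $Ki<l$, then $P_i\le r^{\beta'}$, and we use (4.3) together with Lemma 3.1(b) for all $Ki$ recursions. In both cases there are at most $\exp(C(\mu_ir+r^{\beta'}))$ images in $\Gamma_i$.

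We have $\sum_{i\ge j}\mu_i\le C\mu_j$ and $l=O(\log r)$. By (4.6) and (4.1),
$$\log v_\Gamma(r)\le C\big(f(r)+\mu_jr+r^{\beta'}\log r\big)\le Cf(r).$$

By (4.1), constant factors in front of $f$ can be absorbed by rescaling its argument. Thus $v_\Gamma\sim\exp f$. ∎

## 5. Proof of Theorem C

We use two standard facts.

- For simple random walk on an infinite connected regular graph of finite degree, with loops and multiple edges allowed, the return probabilities satisfy $p_i\le C/\sqrt{i+1}$ [19, §14].
- A Markov chain with symmetric transition matrix, started at $z_0$, satisfies the Varopoulos–Carne bound $\mathbb P(Z_t=z)\le2\exp(-\operatorname{dist}(z_0,z)^2/(2t))$. Here distance is measured in the transition graph [9].

Write $H$ for Shannon entropy. Taking logarithms and expectations in the second fact gives
$$\mathbb E\operatorname{dist}(z_0,Z_t)^2\le2t\,(H(Z_t)+\log2).\tag{5.1}$$
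This relation between entropy and displacement is used in [10, 1]. The computation of the expected size of an inverted orbit below is from [5, 1].

### Proof of C(1)

Fix $o\in X$ and identify $L$ with its copy at $o$. Consider the symmetric random walk
$$Z_t=(l_1s_1l_1')\cdots(l_ts_tl_t')$$
with all factors independent. The $s_i$ are uniform on a finite symmetric generating set of $G$. The $l_i$ and $l_i'$ are uniform on a finite symmetric generating set of $L$ that contains the identity. We measure word length, and the growth function $v$, using the support of one step as the generating set.

Put $O_t=\{o(s_1\cdots s_i)^{-1}:0\le i\le t\}$. Let $q_i$ be the probability that the walk $os_1\cdots s_n$ avoids $o$ at all times $1\le n\le i$.

The point $o(s_1\cdots s_i)^{-1}$ does not recur later in the list defining $O_t$ exactly when $os_{i+1}\cdots s_n\ne o$ for all $i<n\le t$. Hence $\mathbb E|O_t|=\sum_{i=0}^tq_i$.

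Decomposing according to the last visit to $o$ gives $\sum_{i=0}^np_iq_{n-i}=1$. Summing over $n\le t$, we get
$$\Big(\sum_{i\le t}p_i\Big)\Big(\sum_{i\le t}q_i\Big)\ge t+1 .$$
Therefore $\mathbb E|O_t|\ge c\sqrt t$.

Let $t\ge1$ and write $Z_t=Y_t\,s_1\cdots s_t$ with $Y_t\in\bigoplus_XL$. Given the $s_i$, the values of $Y_t$ at the points of $O_t$ are independent. Each is a nonempty product of independent variables of entropy at least $\log2$. Hence
$$H_t:=H(Z_t)\ge H(Y_t\mid s_1,\dots,s_t)\ge c\sqrt t.\tag{5.2}$$

By (5.1) and (5.2), $\mathbb E|Z_t|\le C_0H_t^{3/2}$ for a constant $C_0$. For a large integer $r$, let $t$ be the largest integer with $C_0H_t^{3/2}\le r$. Since $H_{t+1}\le H_t+H_1$, we have $H_t\ge cr^{2/3}$.

Conditioning on $|Z_t|$ and using submultiplicativity of $v$, we obtain
$$H_t\le\log(t+1)+\Big(\frac{\mathbb E|Z_t|}r+1\Big)\log v(r)\le\log(t+1)+2\log v(r).$$
As $t\le CH_t^2$, it follows that $\log v(r)\ge cr^{2/3}$ for all large $r$. ∎

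### Proof of C(2)

We may assume $0<\beta<1$. We first show that the Schreier graph has polynomial growth.

Suppose its ball of radius $r$ about $o$ has $V$ points. If the inverted orbit of a word has fewer than $V$ points, choose a point $y$ of the ball outside it. Append a word of length at most $r$ that moves $y$ to $o$. This increases the size of the inverted orbit. Hence $V\le\Delta(rV)\le C(rV)^\beta$, and so $V\le Cr^{\beta/(1-\beta)}$.

Now take $L=\mathbb Z/2$. The wreath product acts on the finite subsets of $X$: the group $G$ translates them, and the generator of $L$ adds or removes $o$. The process $\xi_t=\varnothing\cdot Z_t$ is a symmetric Markov chain. Given the $s_i$, it determines $Y_t$. So $h_t:=H(\xi_t)\ge c\sqrt t$ by (5.2).

A set at distance $r$ from $\varnothing$ is contained in the inverted orbit of a word of length $r$. It therefore has at most $\Delta(r)$ points, all within distance $r$ of $o$. There are at most $\exp(Cr^\beta\log(r+1))$ such sets.

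Conditioning on the distance, and using Jensen's inequality and (5.1), we get
$$h_t\le C\log(t+1)\,\big(1+\mathbb E\operatorname{dist}(\varnothing,\xi_t)^\beta\big)\le C\log(t+1)\,(th_t)^{\beta/2}.$$
Since $h_t\ge c\sqrt t$, letting $t\to\infty$ gives $\frac12(1-\frac\beta2)\le\frac\beta2$. That is, $\beta\ge2/3$. ∎

## 6. The remaining gap

By Theorem C and the proof of Theorem A(2), Corollary 2.4 fails for every $\gamma>1/2$. We have proved it for $\gamma<1/3$.

The proof of Theorem 2.3 uses about $N^2$ pieces because it exploits no independence between the $N$ trajectories inside one piece. If $N^{1+o(1)}$ pieces sufficed, our arguments would give Theorems A and B with $2/3$ in place of $3/4$, and the exponent in Theorem C would be sharp. We conjecture that $2/3$ is the true threshold for inverted orbits and permutational wreath products.
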